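# Coarsening Steiner Instances with Applications to Linear-Time Approximation Schemes in Minor-Free Graphs

Claude

*Autonomous unpublished manuscript*

## Abstract

We present a coarsening technique for the edge-weighted Steiner tree problem in $n$-vertex graphs that exclude a fixed minor $H$. A *coarsening step* cuts the graph into small regions, buys and contracts some edges in each region, and replaces the rest of the region by a small minor. It halves the number of edges, and its errors stay small when summed over any number of steps.

From this we obtain a deterministic $(1+\varepsilon)$-approximation that runs in $O(n)$ time for every fixed $\varepsilon>0$. Even for planar graphs the best previous bound was $O(n\log n)$, due to Borradaile, Klein and Mathieu (TALG 2009). For $H$-minor-free graphs the best previous scheme, due to Le (2026), is randomized and takes $n^{O_H(1/\varepsilon)}$ time.

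As a second application we make the dependence on $\varepsilon$ additive, which gives a running time of $O_H(n)+f_H(\varepsilon)$. In particular, a $(1+o(1))$-approximate Steiner tree can be found in linear time.

## 1 Introduction

Connecting a given set of sites at the lowest cost is one of the basic tasks of network design. In the *Steiner tree problem* we are given an edge-weighted graph and a set of vertices called *terminals*, and we look for a lightest tree containing all terminals. We write $n$ and $m$ for the numbers of vertices and edges. In general graphs it is NP-hard to approximate the problem within a factor below $96/95$ [9]. In planar graphs it is still NP-hard [18], but it has an *approximation scheme*, i.e., an algorithm that finds a tree of at most $1+\varepsilon$ times the optimal weight for any given $\varepsilon>0$. A scheme is *efficient* if it takes $f(\varepsilon)n^{O(1)}$ time, and it is a *linear-time* scheme if it takes $f(\varepsilon)n$ time.

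Linear-time schemes are known for the traveling salesman problem in planar graphs [23] and in Euclidean spaces of fixed dimension [3]. For Steiner trees in planar graphs, the best dependence on $n$ has remained the $O(n\log n)$ of Borradaile, Klein and Mathieu [6]. Borradaile, Demaine and Tazari [5] extended this bound to graphs of bounded genus. To our knowledge, the best ratio achieved in linear time is $2$, due to Tazari and Müller-Hannemann [28].

Much less is known for the wider class of graphs that exclude a fixed minor $H$. The planar scheme first computes a light subgraph containing a near-optimal tree, and this computation relies on an embedding. Cohen-Addad et al. [11] found such subgraphs in $H$-minor-free graphs for the subset traveling salesman problem. For Steiner trees, quasi-polynomial schemes were given by Cohen-Addad [10] and by Cohen-Addad et al. [12]. The first polynomial-time scheme is a recent result of Le [24]. It is randomized and takes $n^{O_H(1/\varepsilon)}$ time, so it is not efficient.

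We give a deterministic linear-time scheme for $H$-minor-free graphs (Theorem 19). This settles the dependence on $n$ for planar graphs, for graphs of bounded genus and for all other proper minor-closed classes. We then strengthen the time bound to $O_H(n)+f_H(\varepsilon)$ (Theorem 20). Our dependence on $\varepsilon$ is far worse than the $2^{\mathrm{poly}(1/\varepsilon)}$ known for planar graphs [6], and we make no attempt to optimize it.

The scheme needs neither a light subgraph nor a tree decomposition. It halves the instance repeatedly by working on small regions. In each region it first buys and contracts edges until the number of terminals is comparable to the number of boundary vertices. It then removes most of the other vertices. The main difficulty is that errors must not pile up over logarithmically many steps. We control them with a potential that assembles a solution from trees with few terminals and charges each tree a small surcharge per terminal. The surcharge forces nearby terminals to be connected by light trees, and hence locally. The errors of a step can then be charged either to the edges it buys or to a convergent series.

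Multilevel coarsening is a standard heuristic in graph partitioning [21]. Frederickson [15] and Reed and Wood [27] contract small connected sets to speed up separator computations, and linear-time divisions of minor-free graphs into regions appear in [20, 28]. We need a version whose running time does not depend on the size of the regions. We derive it along these known lines from the cloud partition of Hammer, Kammer and Meintrup [19].

Our removal of non-terminals is closest to the work of Chang and Conroy [7]. They construct minors of near-linear size that approximately preserve the distances between terminals. Following Chang, Krauthgamer and Tan [8], they also apply their construction region by region to make it fast. We cannot use their theorem directly. It concerns distances rather than trees, and its size bound depends on the edge weights, which we cannot afford in regions of constant size. Our construction shares with theirs the use of portals on shortest-path separators [1, 29] and the idea of rerouting a path that comes close to a separator. Our passage from trees to paths is a metric analogue of arguments with weak coloring numbers [22] and tree closures [14]. Running a quasi-polynomial scheme on tiny instances to obtain a faster scheme has been done for vehicle routing [2].

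Section 2 lists the results that we use, and Section 3 computes the regions. Section 4 removes non-terminals. Section 5 removes terminals and assembles the coarsening step. Sections 6 and 7 contain the two applications.

## 2 Background

We use a word RAM with words of $\Omega(\log n)$ bits. Edge weights are positive integers occupying $O(1)$ words, since edges of weight zero can be contracted beforehand. The leading bit of a word can be located in constant time [16]. Strings of total length $N$ over an alphabet of size $s$ can be sorted in $O(N+s)$ time.

Graphs are simple. After a contraction we delete loops and keep only a lightest edge among parallel ones. Throughout we fix $h=|V(H)|$ and work with $K_h$-minor-free graphs. These have $O(n)$ edges [25], and adding one vertex to such a graph gives a $K_{h+1}$-minor-free graph. Unless we say otherwise, hidden constants depend only on $h$.

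We write $w(J)$ for the weight of a subgraph $J$ and $d_G$ for the distance in $G$. For a vertex set $S$, let $\mathrm{st}_G(S)$ be the least weight of a connected subgraph containing $S$. If $|S|$ is bounded, an optimal tree can be found in polynomial time [13]. An *instance* $(G,T)$ is a connected graph with a nonempty terminal set. A *solver of ratio $\alpha$* returns a tree containing $T$ of weight at most $\alpha\,\mathrm{st}_G(T)$.

Let $Y$ be a tree and $Z$ a set of its vertices that includes all leaves. To *cut $Y$ at $Z$* is to partition its edges into maximal subtrees with no inner vertex in $Z$. There are fewer than $|Z|$ such *pieces*. Their leaves lie in $Z$, and no piece has more leaves than $Y$.

A *division* of a graph is a partition of its edges into subgraphs called *regions*. The *boundary* $\partial R$ of a region $R$ consists of its vertices that also lie in another region.

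We rely on the following four results.

**Lemma 1 ([27]).** *In $O(n)$ time, the vertices of a $K_h$-minor-free graph can be partitioned into sets $A,S,B$ such that no edge joins $A$ and $B$, $|A|,|B|\le 2n/3$, and $|S|=O(n^{2/3})$.*

Apply Lemma 1 recursively to all parts with more than $t^3$ vertices. A part with $n'$ vertices charges $O(n'^{-1/3})$ to each of them, and the charges to one vertex form a geometric series. Hence in $O(n\log n)$ time we find $O(n/t)$ vertices whose removal leaves components with at most $t^3$ vertices.

**Lemma 2 ([17]).** *If $A$ is a set of vertices of a $K_h$-minor-free graph, then the vertices outside $A$ have $O(|A|)$ distinct nonempty neighborhoods in $A$.*

By the bound on the number of edges, the sizes of these distinct neighborhoods also sum to $O(|A|)$. Moreover, a neighborhood shared by $h$ vertices has fewer than $h$ elements, because $K_{h,h}$ has a $K_h$ minor.

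The next lemma results from removing shortest-path separators recursively, one path at a time.

**Lemma 3 ([1]).** *For a weighted $K_h$-minor-free graph $G$ with $n\ge2$, one can compute in polynomial time a labeling $\lambda\colon V(G)\to\{1,\dots,D\}$ with $D=O(\log n)$ and the following property. Let $G_\ell$ be induced by the vertices of label at least $\ell$. In every component $C$ of $G_\ell$, the vertices of label $\ell$ are the vertices of a shortest path of $C$.*

We call these paths *separator paths*.

**Lemma 4 ([4]).** *Let $(G,T)$ be an instance and $k\ge1$ an integer. There is a connected hypergraph on $T$ whose hyperedges $S$ have at most $2^k$ elements and satisfy $\sum_S \mathrm{st}_G(S)\le(1+1/k)\,\mathrm{st}_G(T)$.*

## 3 Dividing $H$-Minor-Free Graphs

In this section we compute a division with small regions and a small total boundary. We begin by breaking the graph into small components. The clouds in the next proof, and the merging of small clouds that have the same neighbors, are from [19].

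**Lemma 5.** *Given a $K_h$-minor-free graph $G$ and an integer $s\ge2$, we can find in $O(n)$ time a set $X$ of $O(n/s)$ vertices such that every component of $G-X$ has $O(s^8)$ vertices.*

*Proof.* We first achieve time $O(n+(n/s)\log n)$. Repeatedly start a breadth-first search on the unvisited vertices, and stop it when it has collected $s$ vertices or cannot continue. The collected set is a *big cloud* in the first case and a *small cloud* otherwise. There are at most $n/s$ big clouds. Two small clouds are never adjacent, since the earlier search could have continued. A small cloud without neighbors is a component of $G$, and we ignore it.

Sort the small clouds into *classes* by their sets of adjacent big clouds. Contract every big cloud and one cloud of each class, and delete the other clouds. The resulting minor $M$ has $O(n/s)$ vertices, by Lemma 2 applied to the minor in which all clouds are contracted. By the remark after Lemma 1 with $t=s^2$, we find a set $X'$ of $O(n/s^3)$ vertices such that the components of $M-X'$ have at most $s^6$ vertices.

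Call a class *heavy* if it contains more than $hs^2$ vertices of $G$. A heavy class has at least $h$ clouds, so it is adjacent to fewer than $h$ big clouds. Put all big clouds adjacent to heavy classes into $X$. These contain at most $n/s$ vertices. Also put into $X$ the big clouds and non-heavy classes represented in $X'$, which contain $O(n/s)$ vertices. Every cloud of a heavy class is now a component of $G-X$. Any other component corresponds to a connected part of $M-X'$ whose vertices represent at most $hs^2$ vertices each. It therefore has at most $hs^8$ vertices.

To get linear time, run this procedure with $s_1=\max\{s,\lceil\log n\rceil\}$. Then run it on every remaining component with $s_2=\max\{s,\lceil\log\log n\rceil\}$. Both passes take $O(n)$ time, because $\log s_1=O(s_2)$. If $s_2=s$, we are done. Otherwise the components have $O((\log\log n)^8)$ vertices. Number the vertices of each component starting from $1$, and sort the components by their edge lists. There are only $2^{O((\log\log n)^9)}$ distinct lists. Run the procedure with parameter $s$ once for each of them and copy the results. Each of the three passes removes $O(n/s)$ vertices. ∎

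**Lemma 6.** *There is a constant $\gamma=\gamma(h)$ with the following property. Given a connected $K_h$-minor-free graph with $m\ge1$ edges and an integer $s\ge2$, we can find in $O(m)$ time a division whose regions have at most $\gamma s^8$ vertices and satisfy $\sum_R|\partial R|\le\gamma m/s$.*

*Proof.* Take $X$ from Lemma 5. If $X$ is empty, use a single region. Otherwise make each of the $O(|X|)$ edges inside $X$ a region. For a component $C$ of $G-X$, let $E_C$ be the set of edges with an end in $C$, and let $N(C)\subseteq X$ be its neighborhood. Group the components by $N(C)$. By Lemma 2, applied after contracting the components, there are $O(|X|)$ groups, and their neighborhoods have total size $O(|X|)$.

A group with $|N(C)|\ge h$ has fewer than $h$ members. Hence $|N(C)|$ sums to $O(|X|)$ over the members of all such groups. If such a member has $|N(C)|\le|C|$, make $E_C$ a region. Otherwise $|E_C|=O(|N(C)|)$, and we make each of these edges a region.

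In a group with $|N(C)|<h$, greedily unite the sets $E_C$ into regions, closing a region as soon as it has at least $s$ edges. Over all groups this gives at most $m/s+O(|X|)$ regions. Each has $O(s^8)$ vertices, of which fewer than $h$ are on its boundary. ∎

## 4 Small Minors That Preserve Steiner Trees

In this section we shrink a graph while nearly preserving $\mathrm{st}(S)$ for all sets $S$ of at most $q$ vertices from a given set $K$. We first reduce trees to pairs of vertices. We then connect the pairs by paths that rarely meet, and finally overlay these paths.

Fix integers $q\ge2$ and $a\ge1$. In this section only, hidden constants may depend on $h$, $q$ and $a$. Let $b$ be a power of two that is sufficiently large in terms of $h,q,a$. Let $G$ be a connected $K_h$-minor-free graph with $2\le n\le b^a$ vertices, and write $d=d_G$. Lemma 3 then gives $D=O(\log b)$. It will be essential that the exponents of $b$ in our size bounds do not depend on $a$.

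We break ties between shortest paths lexicographically and call the resulting unique shortest paths *geodesics*. Subpaths of geodesics are geodesics, and two geodesics that meet intersect in a path.

A *scale* is a number $\Delta=b^i$ with $i\in\mathbb Z$. Put
$$c=3a+3,\qquad \rho(\Delta)=\Delta/b^3,\qquad \theta(\Delta)=\Delta/b^{c}.$$
We omit the argument when the scale is clear. Note that $n^3\theta\le\rho$.

An *$x$-component* is a component of the spanning subgraph of $G$ formed by the edges of weight at most $x$. Given a vertex set $U$, an $x$-component is *occupied* if it meets $U$. An occupied $\theta(\Delta)$-component is *active at scale $\Delta$* if it lies in the same $\Delta$-component as another occupied $\theta(\Delta)$-component.

**Observation 7.** *Summed over all scales, there are at most $2c|U|$ active components.*

*Proof.* Let $\kappa(x)$ be the number of occupied $x$-components. At most $2(\kappa(b^{i-c})-\kappa(b^i))$ components are active at scale $b^i$. For each residue of $i$ modulo $c$, these terms telescope to at most $2|U|$. ∎

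The next lemma is our only use of separator paths. We call $p(x)$ the *portal* of $x$.

**Lemma 8.** *For each scale $\Delta$ we can assign to every vertex $x$ a rank in $\{1,\dots,D\}$, a vertex $p(x)$ with $d(x,p(x))\le2\rho$, and a set $P(x)$ of fewer than $b^4$ vertices, such that the following holds. If a path of length at most $\Delta$ starts within distance $\rho$ of a vertex $v$, and its last vertex $x$ has minimum rank on the path, then $p(x)\in P(v)$.*

*Proof.* Split each separator path into *cells*, where cell $i$ holds the vertices whose distance along the path from its first vertex lies in $[i\rho,(i+1)\rho)$. Let $\pi(x)$ be a vertex of smallest label within distance $\rho$ of $x$. The rank of $x$ is $\lambda(\pi(x))$, and $p(x)$ is the first vertex of the cell of $\pi(x)$.

For each $\ell\le\lambda(v)$, consider the vertices of label $\ell$ whose distance from $v$ in $G_\ell$ is at most $\Delta+2\rho$. They lie on one shortest path of $G_\ell$, and hence on a subpath of length at most $2\Delta+4\rho$. Put the first vertices of their cells into $P(v)$. Then $|P(v)|\le D(2b^3+6)<b^4$.

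Now take a path as in the statement, and let $\ell$ be the rank of $x$. Every vertex within distance $\rho$ of the path has label at least $\ell$. We can therefore walk inside $G_\ell$ from $v$ to the start of the path, along the path, and on to $\pi(x)$. This walk has length at most $\Delta+2\rho$, so $p(x)\in P(v)$. ∎

We view a set $\Pi$ of pairs of distinct vertices as a graph in which $\{u,v\}$ has weight $d(u,v)$.

**Lemma 9.** *Given a set $K$ of $k\ge2$ vertices, we can construct a set $\Pi$ of at most $kb^{4q+1}$ pairs such that $\mathrm{st}_\Pi(S)\le(1+1/b)\,\mathrm{st}_G(S)$ for all $S\subseteq K$ with $2\le|S|\le q$.*

*Proof.* Start with the pairs of a minimum spanning tree of $K$ under $d$. Take $U=K$. For every scale and every component active at that scale, choose a *representative* $t\in K$ in the component. For every set of at most $q$ vertices of $P(t)\cup\{t\}$, compute an optimal Steiner tree. Cut it at the vertices of this set and at its branching vertices, and add the pairs of ends of the resulting $O(1)$ paths to $\Pi$. By Observation 7, $|\Pi|=O(kb^{4q})$, which is at most $kb^{4q+1}$.

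Let $S$ be as in the statement and put $y=\mathrm{st}_G(S)$. Choose the scale with $\Delta/b<2y\le\Delta$, so that $\rho<2y/b^2$. The set $S$ lies in one $\Delta$-component. It does not lie in one $\theta$-component, since that would give $y\le n\theta\le\rho$. Hence every $\theta$-component meeting $S$ is active. Let $S'$ be the set of their representatives. A vertex of $S$ is within distance $n\theta$ of its representative, so the minimum spanning tree joins the two by a path of length at most $n^2\theta\le\rho$. It remains to connect $S'$ in $\Pi$.

Let $Y$ be an optimal tree for $S'$. Then $w(Y)\le y+q\rho\le\Delta$. Order the vertices of $Y$ by rank, breaking ties arbitrarily. Define an auxiliary rooted tree on $V(Y)$ by taking the earliest vertex as the root, deleting it, and treating the remaining components of $Y$ recursively. In the auxiliary tree, the lowest common ancestor of two vertices is the earliest vertex on the path of $Y$ between them.

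Let $Z$ be the closure of $S'$ under lowest common ancestors. Then $|Z|<2q$, and every member of $Z$ is an ancestor of a member of $S'$, where a vertex counts as its own ancestor. Cut $Y$ at $Z$. The lowest common ancestor of two leaves of a piece lies in $Z$ and on the path between them, so it is one of the two. Thus the leaves of a piece form a chain, and all of them are ancestors of a single $t\in S'$. Each such leaf $z$ has minimum rank on the path of $Y$ from $t$ to $z$. Lemma 8 gives $p(z)\in P(t)$.

A piece has at most $q$ leaves. Hence $\Pi$ connects their portals at a cost of at most the weight of the piece plus $2q\rho$. Pieces that share a vertex $z$ share the portal $p(z)$. Finally, each $t\in S'$ satisfies $p(t)\in P(t)$, so $\Pi$ joins $t$ to $p(t)$ at cost at most $2\rho$. Altogether $\mathrm{st}_\Pi(S)\le y+O(\rho)\le(1+1/b)y$. ∎

The geodesics between the pairs of $\Pi$ may cross quadratically often. We therefore replace them by shared geodesics called *arches*, leaving tiny *gaps* in between. An arch $A$ comes with a scale $\Delta\ge w(A)$ and has *cost* $w(A)+\rho(\Delta)$. A gap is a pair $\{x,y\}$ and has *cost* $n\cdot d(x,y)$.

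**Lemma 10.** *Given a set $\Pi$ of $N$ pairs, we can construct at most $bN$ arches and gaps with the following properties.*

1. *For every scale $\Delta$ and vertex $v$, at most $b^8$ arches of scale $\Delta$ have an inner vertex within distance $\rho(\Delta)$ of $v$.*
2. *Every $\{u,v\}\in\Pi$ is joined by a sequence of arches and gaps of total cost at most $(1+1/b)\,d(u,v)$.*

*Proof.* We *process* a pair $\{u,v\}$ as follows. Choose the scale with $\Delta/b<d(u,v)\le\Delta$. Cut the geodesic from $u$ to $v$ at every vertex whose rank is smaller than that of all earlier vertices, or smaller than that of all later vertices. This gives at most $2D$ pieces. In each piece, the rank of every inner vertex is at least the ranks of both ends.

The *key* of a piece with ends $x,y$ is $\{p(x),p(y)\}$. If there is no arch of scale $\Delta$ with this key yet, the piece becomes one. In either case let $A$ be the arch of scale $\Delta$ with this key, and name its ends $x',y'$ so that $p(x')=p(x)$ and $p(y')=p(y)$. Replace the piece by the pair $\{x,x'\}$, the arch $A$ and the pair $\{y',y\}$. A pair with equal ends is omitted.

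Each new pair has distance at most $4\rho$. As $A$ is a geodesic, it is at most $8\rho$ longer than the piece. Put $\delta=1/(4b)$. Since $\rho<d(u,v)/b^2$ and $D=O(\log b)$, we have $18D\rho\le\delta\,d(u,v)$. Thus the arches used for $\{u,v\}$ cost at most $(1+\delta)d(u,v)$. There are at most $4D$ new pairs, and their distances sum to at most $\delta\,d(u,v)$.

Process the pairs of $\Pi$, then the new pairs, and so on for $a+1$ generations. The pairs left at the end are the gaps. The sequence obtained for $\{u,v\}\in\Pi$ costs at most
$$\Big(\frac{1+\delta}{1-\delta}+n\delta^{a+1}\Big)d(u,v)\le(1+4\delta)\,d(u,v),$$
which is Property 2. The number of arches and gaps is at most $2N(4D)^{a+1}\le bN$.

For Property 1, let an arch of scale $\Delta$ have an inner vertex $z$ within distance $\rho$ of $v$. Lemma 8 applies to the subpaths from $z$ to both ends, so the key of the arch is a subset of $P(v)$. There are at most $b^8$ such keys, and at most one arch for each. ∎

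All vertices of a path of length at most $\Delta$ are within distance $\rho$ of a set of at most $b^3+1$ vertices. Property 1 therefore implies:

$(*)$ A path of length at most $\Delta$ contains inner vertices of at most $b^{12}$ arches of scale $\Delta$.

The number of scales may be large. In the next proof we trim the arches so that only scales within a factor $b^c$ of each other interact.

**Lemma 11.** *For the arches and gaps of Lemma 10 we can construct a subgraph $W$ of $G$ with $O(b^{21}N)$ marked vertices such that all unmarked vertices have degree two in $W$. The ends of every arch and every gap are marked, and their distance in $W$ is at most its cost.*

*Proof.* Let $U$ be the set of ends of arches and gaps, so $|U|\le2bN$.

*Trimming.* Traverse an arch $A$ of scale $\Delta$ from one end, which lies in an occupied $\theta$-component. *Skip* to the last vertex of $A$ in the current $\theta$-component. Unless this is the other end of $A$, follow $A$ to the next vertex that lies in an occupied $\theta$-component, and repeat. The subpaths that we follow are *strands* of scale $\Delta$. No inner vertex of such a strand lies in an occupied $\theta(\Delta)$-component.

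The traversal stops in each component at most once. Every stop other than the first and the last is an active component that contains an inner vertex of $A$. A $\theta$-component has diameter at most $n\theta\le\rho$, so by Property 1 it is such a stop for at most $b^8$ arches of scale $\Delta$. By Observation 7 there are $O(b^9N)$ strands and skips in total.

*Overlaying the strands.* Let $W$ initially consist of $U$ and all strands. Mark $U$ and the ends of all strands. Next consider each strand $X$, of scale $\Delta'$ say, and each arch $A$ whose scale $\Delta$ satisfies $\Delta'\le\Delta<b^c\Delta'$. If $X$ contains an inner vertex of $A$, mark the ends of the path $X\cap A$. By $(*)$, we have now placed $O(b^{21}N)$ marks.

An unmarked vertex $z$ of $W$ is an inner vertex of every strand through it. Suppose it has degree at least three. Then two strands $X$ and $X'$ use different pairs of edges at $z$. Let their scales be $\Delta'\le\Delta$, respectively, and let $A$ be the arch of $X'$. If $\Delta'\le\theta(\Delta)$, the entire arch of $X$ lies in an occupied $\theta(\Delta)$-component. This is impossible because $z$ is an inner vertex of $X'$. Hence $\Delta<b^c\Delta'$. But then $z$, being an end of $X\cap A$, is marked, a contradiction.

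*Closing skips and gaps.* Give each skip of an arch of scale $\Delta$ the *tolerance* $\omega=n\theta(\Delta)$. Give each gap $\{x,y\}$ the tolerance $\omega=d(x,y)$. In both cases the geodesic $C$ between the two ends has length at most $\omega$ and lies in an occupied $\omega$-component. Its ends are marked vertices of $W$.

We handle these geodesics in order of nondecreasing tolerance. A *block* is a component of the graph obtained from the current $W$ by deleting all edges heavier than the current $\omega$. To handle $C$, do the following.

- (i) Mark one vertex in every block that meets $C$ and has no mark.
- (ii) Cut $C$ at its vertices in $W$ and go through the resulting subpaths. Whenever the ends of a subpath lie in different current blocks, add it to $W$ as an *ear* and mark its ends.

Unmarked vertices still have degree two. The ends of $C$ now lie in one block, so their distance in $W$ is at most $n\omega$. This is the required bound for a gap. An arch $A$ has at most $n$ skips, so its ends are at distance at most $w(A)+n^3\theta\le w(A)+\rho$ in the final $W$.

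*Counting the new marks.* Let $B$ be a block that receives a mark in (i), and let $z\in B\cap C$. Earlier ears have marked ends and no edge heavier than $\omega$, so $B$ meets no ear. Hence $z$ is an inner vertex of a strand $X$. Let $A$ be the arch of $X$ and $\Delta$ its scale. The ends of $X$ are marked, so $X$ has an edge heavier than $\omega$ on each side of $z$. This gives $\Delta>\omega$. Also $\theta(\Delta)<\omega$, because $z$ lies in an occupied $\omega$-component but in no occupied $\theta(\Delta)$-component.

There are thus at most $c$ possible scales, and by $(*)$ at most $cb^{12}$ possible arches $A$. The path $C\cap A$ contains $z$ and has no edge heavier than $\omega$. It therefore lies within $X$ and within $B$, so $A$ determines $B$. Consequently (i) places $O(b^{12})$ marks per geodesic and $O(b^{21}N)$ marks overall.

Finally, consider the number of blocks that contain a mark. It starts at $O(b^{21}N)$, does not increase when $\omega$ grows, and increases only through (i). Every ear lowers it by one. Hence there are $O(b^{21}N)$ ears. ∎

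A *reduction of $G$ for $K$* is a graph $G'$ with $K\subseteq V(G')\subseteq V(G)$ in which each edge stands for a path of $G$ with the same ends and weight. These paths must be internally disjoint and have no inner vertex in $V(G')$. In particular, $G'$ is a minor of $G$.

**Theorem 12.** *Fix $h,q,a$, and let $b$ be a sufficiently large power of two. Given a weighted $K_h$-minor-free graph $G$ with at most $b^a$ vertices and a set $K\subseteq V(G)$, we can compute in $b^{O(1)}$ time a reduction $G'$ of $G$ for $K$ with at most $|K|\,b^{4q+23}$ edges such that*
$$\mathrm{st}_{G'}(S)\le(1+3/b)\,\mathrm{st}_G(S)\qquad\text{for all } S\subseteq K \text{ with } |S|\le q.$$

*Proof.* Treat the components of $G$ separately. A component with at most one vertex of $K$ needs no edges. To every other component apply Lemmas 9, 10 and 11. The resulting graph $W$ has the vertices of $K$ among its marks, and $\mathrm{st}_W(S)\le(1+1/b)^2\,\mathrm{st}_G(S)$. Suppress all unmarked vertices, adding up the weights. What remains is $K_h$-minor-free with $O(|K|b^{4q+22})$ vertices, so it has at most $|K|b^{4q+23}$ edges.

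A scale $\Delta$ has an active component only if some edge weight lies in $(\theta(\Delta),\Delta]$. Every other scale that we use is the scale of a processed pair. Hence only $b^{O(1)}$ scales occur, and all constructions take $b^{O(1)}$ time. ∎

## 5 Graph Coarsening Framework for Steiner Instances

Theorem 12 shrinks a region only if the region has few terminals. In this section we show how to reach that situation. Let $1/\varepsilon\ge20$ be an integer and put
$$q=2^{1/\varepsilon},\qquad L=2q/\varepsilon,\qquad g=8L/\varepsilon,\qquad e=2g+4q+24,\qquad a=8e+9.$$
Choose $b_0\ge\max\{2\gamma,16L\}$ so large that Theorem 12 holds for all powers of two $b\ge b_0$, and fix such a $b$.

We begin with the potential. A *plan* for $(G,T)$ is a family of subsets of $T$, each with at most $q$ elements, that forms a connected hypergraph on $T$. The *price* of a set $S$ is
$$\big(1+\varepsilon|S|/q\big)\,\mathrm{st}_G(S),$$
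which lies between $\mathrm{st}_G(S)$ and $2\,\mathrm{st}_G(S)$. Sets with fewer than two elements are always discarded. Let $\Phi(G,T)$ be the least total price of a plan. By Lemma 4,
$$\mathrm{st}_G(T)\le\Phi(G,T)\le(1+\varepsilon)^2\,\mathrm{st}_G(T).\tag{1}$$

**Lemma 13.** *Every optimal plan has the following properties.*

1. *The incidence graph between the terminals and the sets of the plan is a tree.*
2. *If a set $S$ lies on the path of this tree between terminals $t$ and $t'$, then $\mathrm{st}_G(S)\le L\,d_G(t,t')$.*
3. *If $Y_S$ is an optimal tree for a set $S$ of the plan, then no terminal is an inner vertex of $Y_S$.*

*Proof.* Removing one element from $S$ lowers its price by at least $(\varepsilon/q)\,\mathrm{st}_G(S)>0$. An incidence on a cycle could be removed without losing connectivity, which proves Property 1.

For Property 2, remove from $S$ the terminal that precedes it on the path, and add the set $\{t,t'\}$. The result is again a plan. By optimality, $(\varepsilon/q)\,\mathrm{st}_G(S)\le2\,d_G(t,t')$.

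For Property 3, suppose that a terminal $x$ is an inner vertex. Split $Y_S$ at $x$ into two trees $Y_1,Y_2$, each with at least one edge. Replace $S$ by the two sets $S_i=(S\cap V(Y_i))\cup\{x\}$. Each $S_i$ misses a leaf of $Y_S$, and all leaves of $Y_S$ belong to $S$. So $|S_i|\le|S|$, and the total price does not grow. If $x\in S$, then $|S_i|<|S|$ and the price drops. If $x\notin S$, we obtain an optimal plan whose incidence graph has gained one vertex and two edges, and hence has a cycle. Both cases are contradictions. ∎

Now let $(G,T)$ be a $K_h$-minor-free instance with $m$ edges and more than $b^a$ vertices. Apply Lemma 6 with $s=b^{e+1}$ and write $\beta_R=|\partial R|$. Every region has fewer than $b^a$ vertices, and
$$\sum_R\beta_R\le \frac{m}{2b^{e}}.\tag{2}$$
There are at least two regions and $G$ is connected, so $\beta_R\ge1$.

Let $I_R$ be the set of terminals of $R$ that are not in $\partial R$. Take a minimum spanning tree of $I_R$ under the distance $d_R$, which may be infinite. Let $\mu_R(1)\ge\mu_R(2)\ge\cdots$ be its edge lengths, followed by zeros. Then $\tau_R(j)=\sum_{i\ge j}\mu_R(i)$ is the least length of a spanning forest of $I_R$ with at most $j$ trees.

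**Observation 14.** *If $I_R$ is contained in at most $j$ components of a subgraph $J$ of $R$, then $\tau_R(j)\le2w(J)$. In particular, $\sum_R\tau_R(\beta_R)\le2\,\Phi(G,T)$.*

*Proof.* For the first claim, walk around a spanning tree of each component. For the second, intersect an optimal Steiner tree with $R$. Each component of the intersection contains a boundary vertex, unless it is the entire tree. So there are at most $\beta_R$ components. Sum over all regions and use (1). ∎

The next lemma picks a length below which the connections in $R$ can be decided locally.

**Lemma 15.** *For every region $R$ there is an integer $j$ with $\beta_R\le j\le2\beta_Rb^{2g}$ and*
$$8L\,j\,\mu_R(j)\le\varepsilon\,\tau_R(j)+\tau_R(\beta_R)/b.\tag{3}$$

*Proof.* We omit the subscript $R$. By Observation 14, $\tau(\beta)$ is finite. Let $j^*=\beta b^{2g}$, and suppose that (3) fails for all $j$ with $\beta\le j<j^*$. For these $j$ we have $\mu(j)>\tau(j)/(gj)$, and so $\tau(j+1)\le(1-1/(gj))\,\tau(j)$. Since $\sum_{j=\beta}^{j^*-1}1/j\ge\ln(j^*/\beta)$, it follows that
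$$\tau(j^*)\le(\beta/j^*)^{1/g}\,\tau(\beta)=\tau(\beta)/b^2.$$
Now $2j^*\mu(2j^*)\le2\tau(j^*)\le2\tau(\beta)/b^2$. As $b\ge16L$, inequality (3) holds for $j=2j^*$. ∎

Let $j_R$ be the least such $j$ and abbreviate $\mu_R=\mu_R(j_R)$. Delete the $j_R-1$ longest edges of the spanning tree of $I_R$, or all edges if there are fewer. We call the remaining edges *links* and the vertex sets of the remaining trees *clusters*. Links have length at most $\mu_R$, and there are at most $j_R$ clusters.

Assume that we have a solver of ratio $\alpha\le2$ for $K_{h+1}$-minor-free instances. If $\mu_R=0$, all clusters are single vertices, and we set $F_R=\emptyset$. Otherwise we perform the following *first local computation* on $R$.

1. *Promote* to a terminal every vertex of $\partial R$ whose distance in $R$ from $I_R$ is at most $L\mu_R$.
2. Join a new vertex $r$ to every vertex of $I_R$ by an edge of weight $\mu_R$. Run the solver on the component of $r$ in this extension of $R$, with terminals $I_R\cup\{r\}$.
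3. Delete $r$ from the returned tree. While the ends of some link lie in different components, add a shortest path of $R$ between them. Let $F_R$ be the resulting edge set.

If $r$ has degree $k$ in the returned tree, Step 3 removes weight $k\mu_R$ and adds fewer than $k$ paths of length at most $\mu_R$. Hence $F_R$ is no heavier than the returned tree, and it connects each cluster.

Let $T^+$ consist of $T$ and all promoted vertices, and let $F=\bigcup_RF_R$. Let $\bar G$ be obtained from $G$ by contracting $F$, and let $\bar T$ be the image of $T^+$.

**Lemma 16.** $\;\Phi(\bar G,\bar T)+(1/\alpha-2\varepsilon)\,w(F)\le(1+2/b)\,\Phi(G,T)$.

*Proof.* A vertex promoted in $R$ can be attached to a plan by a two-element set of price at most $2L\mu_R$. Since $\beta_R\le j_R$,
$$\Phi(G,T^+)\le\Phi(G,T)+\sum_R2Lj_R\mu_R.\tag{4}$$
Take an optimal plan for $(G,T^+)$ and an optimal tree $Y_S$ for each of its sets. Call $S$ *local to $R$* if it meets $I_R$ and $\mathrm{st}_G(S)\le L\mu_R$. Let $\phi_R$ be the total price of the sets local to $R$.

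If $S$ is local to $R$, then $Y_S\subseteq R$. Indeed, follow any path of $Y_S$ from a vertex of $S\cap I_R$. The first boundary vertex on the path, if there is one, has been promoted. By Lemma 13(3) it is a leaf, so the path cannot leave $R$. It follows that $S\subseteq I_R\cup\partial R$ and that no set is local to two regions.

We next bound $w(F_R)$. Let $J\subseteq R$ be the union of $I_R$ and the trees of the sets local to $R$. At most $\beta_R$ components of $J$ contain a boundary vertex. Consider any other component, a vertex $t\in I_R$ in it, and a link $\{t,t'\}$. By Lemma 13(2), every set $S$ on the path from $t$ to $t'$ in the incidence tree has $\mathrm{st}_G(S)\le L\mu_R$. If a terminal on this path lies in our component, it belongs to $I_R$. The next set is then local to $R$, so the next terminal lies in our component as well. By induction, so does $t'$.

Thus each component of $J$ without a boundary vertex contains a whole cluster, and $J$ has at most $\beta_R+j_R\le2j_R$ components. Joining each of them to $r$ gives a solution to the instance of Step 2. Therefore
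$$w(F_R)\le\alpha\,(\phi_R+2j_R\mu_R).\tag{5}$$
This also holds trivially if $\mu_R=0$.

Finally we build a plan for $(\bar G,\bar T)$. Map every set of our plan to its image, which increases no price. The images of the sets local to $R$ lie in the image of $I_R\cup\partial R$, which has at most $2j_R$ vertices. Hence fewer than $2j_R$ of them suffice to connect everything that they connect together. Keep these and discard the other sets local to $R$. Each kept set has price at most $2L\mu_R$, so
$$\Phi(\bar G,\bar T)\le\Phi(G,T^+)-\sum_R\phi_R+\sum_R4Lj_R\mu_R.\tag{6}$$
Combining (4), (5) and (6) gives
$$\Phi(\bar G,\bar T)+w(F)/\alpha\le\Phi(G,T)+\sum_R8Lj_R\mu_R.$$
As $F_R$ connects each cluster, Observation 14 gives $\tau_R(j_R)\le2w(F_R)$. By (3) and Observation 14, the last sum is at most $2\varepsilon\,w(F)+2\Phi(G,T)/b$. ∎

Every edge of $\bar G$ comes from an edge of $G$, so $\bar G$ inherits a division into regions $\bar R$. Let $K_R$ be the set of vertices of $\bar R$ that lie in $\bar T$ or on the boundary of $\bar R$. The *second local computation* replaces $\bar R$ by its reduction for $K_R$ from Theorem 12. Form the union of $\bar T$ and all these reductions. Let $G'$ be its component containing $\bar T$, which exists by the next proof, and let $T'=\bar T$. This completes the *coarsening step*.

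**Theorem 17.** *The coarsening step produces a $K_h$-minor-free instance $(G',T')$ with at most $m/2$ edges such that*
$$\Phi(G',T')+(1/\alpha-2\varepsilon)\,w(F)\le(1+6/b)\,\Phi(G,T).$$
*Any solution $Y'$ of $(G',T')$ can be lifted in $O(m)$ time to a solution of $(G,T)$ of weight at most $w(Y')+w(F)$. The step takes $O(m)$ time outside the local computations. For each region, these take time polynomial in $b$ (for fixed $h$ and $\varepsilon$), plus at most one call of the solver on at most $b^a$ vertices.*

*Proof.* Consider the set of vertices of $G$ that is contracted to a vertex of $\bar R$. It is connected and meets $R$. If it avoids $\partial R$, then all its incident edges belong to $R$ and all its terminals belong to $I_R$. Hence every vertex of $K_R$ is the image of a vertex of $I_R\cup\partial R$, and
$$|K_R|\le2j_R\le\beta_Rb^{2g+1}.$$
By Theorem 12, the reduction of $\bar R$ has at most $\beta_Rb^{e}$ edges. By (2), the reductions have at most $m/2$ edges in total. They keep all boundary vertices, so their union is a minor of $\bar G$ and hence of $G$.

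Let $S\subseteq\bar T$ have at most $q$ elements. Cut an optimal tree for $S$ in $\bar G$ at its terminals and boundary vertices. Each piece lies in one region $\bar R$ and has at most $q$ leaves, all in $K_R$. Replace each piece by a tree of the reduction of $\bar R$. This shows that $\bar T$ lies in one component of the union and that $\mathrm{st}_{G'}(S)\le(1+3/b)\,\mathrm{st}_{\bar G}(S)$. Thus $\Phi(G',T')\le(1+3/b)\,\Phi(\bar G,\bar T)$, and the claimed inequality follows from Lemma 16.

To lift $Y'$, expand its edges into paths, map their edges back to $G$, and add $F$. One component of the result contains $T$, and we output a spanning tree of it. The time bounds follow from Lemma 6 and Theorem 12. ∎

## 6 Applications: A Linear-Time Approximation Scheme

In this section we iterate the coarsening step. Later steps work on exponentially smaller graphs, so they can afford a larger parameter $b$. Let $b_i$ be the least power of two that is at least $b_0i^2$. Here hidden constants may depend on $h$ and $\varepsilon$.

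**Lemma 18.** *Suppose there is a solver of ratio $\alpha\le2$ for $K_{h+1}$-minor-free instances with nondecreasing running time $t(n)$. Then there is a solver of ratio $(1+\varepsilon)^3/(1/\alpha-2\varepsilon)$ for $K_h$-minor-free instances with running time*
$$O\Big(m\sum_{1\le i\le\log_2m+2}2^{-i}\big(b_i^{O(1)}+t(b_i^{\,a})\big)\Big).$$

*Proof.* Let $(G_1,T_1)$ be the input. In round $i$, if $G_i$ has at most $b_i^{\,a}$ vertices, run the given solver on it and lift the solution back through all earlier rounds. Otherwise perform a coarsening step with parameter $b_i$, which yields an edge set $F_i$ and an instance $(G_{i+1},T_{i+1})$.

The graph $G_i$ has at most $m/2^{i-1}$ edges, and hence at most that many regions. The last round $\ell$ satisfies $2^{\ell}\le4m$, so its single call of the solver is also covered by the stated time bound.

Put $\sigma=1/\alpha-2\varepsilon>0$ and $\Psi_i=\Phi(G_i,T_i)+\sigma\sum_{k<i}w(F_k)$. Theorem 17 gives $\Psi_{i+1}\le(1+6/b_i)\Psi_i$. Since $\sum_i6/b_i\le12/b_0\le\varepsilon/2$, we obtain from (1) that
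$$\Psi_\ell\le(1+\varepsilon)\Psi_1\le(1+\varepsilon)^3\,\mathrm{st}_{G_1}(T_1).$$
The output weighs at most $\alpha\,\Phi(G_\ell,T_\ell)+\sum_{k<\ell}w(F_k)\le\Psi_\ell/\sigma$. ∎

Applying the lemma twice turns exhaustive search into a linear-time algorithm.

**Theorem 19.** *For every graph $H$ and every $\varepsilon>0$, a $(1+\varepsilon)$-approximate Steiner tree in an edge-weighted $H$-minor-free graph with $n$ vertices can be computed deterministically in $f_H(\varepsilon)\cdot n$ time, where $f_H$ is computable.*

*Proof.* An exact solver for all graphs takes $2^{O(n)}$ time: try every vertex set containing $T$ and compute a minimum spanning tree of the subgraph it induces. Apply Lemma 18 to this solver, with $h+1$ in place of $h$. As $b_i=O(i^2)$, we get a solver for $K_{h+1}$-minor-free instances with running time $t(n)=2^{O((\log n)^{2a})}$. Its ratio $\alpha_1$ satisfies $1/\alpha_1\ge1-5\varepsilon$.

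Apply Lemma 18 to the new solver. The resulting ratio $\alpha_2$ satisfies $1/\alpha_2\ge1-10\varepsilon$, so $\alpha_2\le1+20\varepsilon$. The running time is
$$O\Big(m\sum_{i\ge1}2^{-i}\cdot2^{O((\log(i+1))^{2a})}\Big),\tag{7}$$
and the series converges. For fixed $h$, all constants are computable from $\varepsilon$. Rescaling $\varepsilon$ finishes the proof. ∎

## 7 Applications: Additive Dependence on the Accuracy

Almost all of the work in (7) is spent on the first rounds, in which the regions are tiny. We now avoid repeating that work for identical regions. Hidden constants again depend only on $h$.

**Theorem 20.** *For every graph $H$ there are a constant $c_H$ and a computable function $f_H$ such that, for every $\varepsilon>0$, a $(1+\varepsilon)$-approximate Steiner tree in an edge-weighted $H$-minor-free graph with $n$ vertices can be computed deterministically in $c_Hn+f_H(\varepsilon)$ time.*

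*Proof.* We may assume that $|T|\ge2$. We may also assume that $n$ exceeds any given computable function of $\varepsilon$, since smaller instances can be solved exactly. Under these assumptions we achieve time $O(n)$.

We first make the weights small. Let $w_0$ be the least number such that the edges of weight at most $w_0$ connect $T$. It can be read off a minimum spanning tree, which is computable in $O(n)$ time [26]. We have $w_0\le\mathrm{st}_G(T)\le nw_0$. Delete all edges heavier than $nw_0$ and keep the component of $T$. Round all weights up to multiples of $\varepsilon w_0/n$, and use this quantity as the new unit. This loses a factor of at most $1+\varepsilon$, and all weights become integers of value at most $n^3$.

Now run the algorithm of Theorem 19. By Theorem 17, its work outside the local computations is $O(n)$ in total, independently of $\varepsilon$. Since the series in (7) converges, there is a computable $i_0=i_0(h,\varepsilon)$ such that all rounds after round $i_0$ together take $O(n)$ time. If the algorithm stops in a round $i\le i_0$, the time of its final solver call is bounded in terms of $h$ and $\varepsilon$.

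We modify the first $i_0$ rounds as follows. Before each of the two local computations, round all weights of the current graph up to numbers with at most $k=\lceil\log_2(i_0/\varepsilon)\rceil+3$ significant bits. Such a rounding multiplies $\Phi$ by at most $1+\varepsilon/(4i_0)$ and never makes a solution look lighter than it is. In the proof of Lemma 18, the $2i_0$ roundings thus contribute one more factor of at most $1+\varepsilon$.

Apart from the roundings, the total weight of the graph never grows, so it remains $O(n^4)$. Hence the rounded weights take only $O(2^k\log n)$ values, which we encode by their exponents and leading bits.

A local computation depends only on its region, the weights in it, and which of its vertices are terminals or boundary vertices. After numbering the vertices of a region starting from $1$, we can write these data as a string whose length is linear in the size of the region. In the first $i_0$ rounds this length is bounded in terms of $h$ and $\varepsilon$. So there are at most $(\log n)^{C}$ distinct strings, for some $C=C(h,\varepsilon)$.

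Sort the strings, perform the local computation once for each distinct string, and copy its output to all regions with that string. The output is either a set of edges and vertices of the region, or a reduction together with its edge-disjoint paths. Its size is therefore linear in the size of the region. For sufficiently large $n$, round $i\le i_0$ now takes $O(n/2^i+n/i_0)$ time. These bounds sum to $O(n)$, and rescaling $\varepsilon$ finishes the proof. ∎

Since $f_H$ is computable, we can let $\varepsilon$ tend to zero with $n$ so slowly that $f_H(\varepsilon)=O(n)$. This gives our last result.

**Corollary 21.** *For every graph $H$ there is a deterministic $O(n)$-time algorithm that computes a $(1+o(1))$-approximate Steiner tree in edge-weighted $H$-minor-free graphs.*
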